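\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\mc}{\mathcal}
\newcommand{\la}{\lambda}
\newcommand{\pp}{\mathsf p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\OSp}{\mathrm{OSp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\ev}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\pr}{pr}
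\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\spec}{sp}

\begin{document}

\title[Modular super Kazhdan-Lusztig theory]
{Tensor products and modular super Kazhdan-Lusztig theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in odd characteristic, the first fundamental theorem of invariant theory for the general linear and ortho-symplectic supergroups holds on an explicit tensor ideal. From this we obtain a Kazhdan-Lusztig theory for these supergroups in {\em every} characteristic $p>2$: the characters of all their irreducible modules are determined by the $p$-Kazhdan-Lusztig polynomials of classical affine Weyl groups.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}

Over the complex numbers, the irreducible characters of the classical Lie superalgebras are governed by canonical bases. For $\mathfrak{gl}(m|n)$, the finite-dimensional characters were found by Serganova \cite{Se96} and Brundan \cite{Br03}, and Brundan's conjecture for the BGG category $\mc O$ was proved in \cite{CLW15}. The ortho-symplectic case was settled by means of $\imath$-canonical bases in \cite{BW18, Bao17}. Bao, Wang and Watanabe \cite{BWW20} then constructed $\imath$-canonical bases on tensor products and covered all parabolic categories.

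\subsection{}

For a reductive group in characteristic $p$, the relevant basis is the $p$-canonical basis of an affine Hecke algebra. It gives the characters of the tilting modules \cite{RW18, AMRW19, RW22}, and these determine the irreducible characters \cite{So20}.

Much less is known about supergroups in characteristic $p$. The simple modules were classified by Brundan and Kujawa \cite{BK03} for $\GL(m|n)$, and by Shu and Wang \cite{SW08} for the ortho-symplectic supergroups. Translation functors and blocks for $\GL(m|n)$ are described in \cite{Ku06, MZ18}. To our knowledge, the irreducible characters have been available only in small rank or for special weights, even if one assumes that $p$ is large and regards all characters of reductive groups as known.

\subsection{}

In this paper we solve the irreducible character problem for both families of supergroups, for all $p>2$ and all highest weights, in terms of $p$-Kazhdan-Lusztig polynomials. Since the problem contains the one for $\GL_m$, it is natural that these polynomials take the place of the ordinary ones.

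\subsection{}

Let $V$ be a superspace of dimension $(m|n)$, and let $G$ be $\GL(V)$ or $\OSp(V)$. The tensor products of copies of $V$ and $V^*$ carry actions of (walled) Brauer algebras. In characteristic $p$, the same algebras are the centralizers of $\GL_N$ or $\mathrm O_N$, for large $N\equiv m-n \pmod p$. This suggests comparing $G$ with a classical group. The obstacle is that Schur-Weyl duality fails for supergroups in characteristic $p$: Coulembier, Etingof, Kleshchev and Ostrik \cite{CEKO23} showed that there are invariants which do not come from diagrams.

Our first main result (Theorem~\ref{thm:FFT}) is that this failure disappears on a tensor ideal. We exhibit a simple Kac module $K_r$ for $\GL(V)$, induced from a Steinberg module, such that every $G$-homomorphism between tensor spaces which factors through some $K_r\otimes M$ is a linear combination of diagrams.

The proof studies Casimir operators on $K\otimes V^{\otimes d}$ for a typical Kac module $K$, a setting due to Brundan and Stroppel \cite{BS12} in characteristic zero. We record such operators by their expectation values in the sense of \cite{EV99}. A direct computation produces the operators that we need only up to a factor which need not be invertible. The main new observation is that twisting the top of $K$ by a determinant changes this factor to a coprime one, but does not change the space of expectation values. The passage from $\GL(V)$ to $\OSp(V)$ adapts the geometric method of \cite{DLZ18}.

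\subsection{}

For large $N\equiv m-n\pmod p$, the character of an indecomposable tilting summand of a tensor space for $\GL_N$ or $\SO_N$ is a polynomial $t_\kappa$ in the power sums. Its coefficients with respect to the Weyl characters are values of antispherical $p$-Kazhdan-Lusztig polynomials. Let $\spec(t_\kappa)$ be the result of evaluating the power sums on $V$. For $\kappa$ in an explicit set $\mc P$, we prove that $\spec(t_\kappa)$ is zero or the character of an indecomposable $G$-module, and that all tilting characters with sufficiently dominant highest weight are obtained in this way; see Theorem~\ref{thm:tilting}. In characteristic zero, summands of tensor spaces were treated along such lines in \cite{CW12, CH17}.

Following an idea of Sobaje \cite{So20}, we then restrict to a high Frobenius kernel. This gives all composition multiplicities of the Verma modules over the distribution algebra of $G$ (Theorem~\ref{thm:KL}):
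\[
[M(\mu+\gamma):L(\mu)]=\text{the coefficient of $e^{\xi-\gamma}$ in }\
\spec(t_\kappa)\,\frac{\prod_{\alpha\in\Phi_0^+}(1-e^{-\alpha})}{\prod_{\beta\in\Phi_1^+}(1+e^{-\beta})}.
\]
Here $\xi$ is an explicit dominant weight which is $p$-adically close to $-\mu-2\rho$, and $\kappa\in\mc P$ is chosen so that $\xi$ is a maximal weight of $\spec(t_\kappa)$.

\subsection{}

Section~\ref{sec:tensor} contains the proof of Theorem~\ref{thm:FFT}. The character formulas are derived in Section~\ref{sec:KL}. Standard facts about reductive groups, their Frobenius kernels and their tilting modules are taken from \cite[Part II]{Jan03}.

\section{Homomorphisms between tensor product modules}
\label{sec:tensor}

\subsection{}

Let $k$ be an algebraically closed field of characteristic $p>2$, and let $V=V_0\oplus V_1$ be a superspace of dimension $(m|n)$, with $m,n\ge1$. Let $G$ be $\GL(V)$, or let $n$ be even and $G=\OSp(V)$. Denote by $G^\circ$ the identity component of $G$, and by $\g=\g_{\bar0}\oplus\g_{\bar1}$ its Lie superalgebra. The even group underlying $G^\circ$ is
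\[
H=\GL_m\times\GL_n\qquad\text{or}\qquad H=\SO_m\times\Sp_n .
\]
Let $T\subset H$ be the diagonal torus and $X$ its character group. Modules are rational and, unless the context says otherwise, finite-dimensional. Their parity is given by the action of $\mathrm{diag}(1_{V_0},-1_{V_1})\in T$. A $G^\circ$-module is the same as an $H$-module with a compatible action of $\g$.

For an $H$-module $E$, put $\Ind E=U(\g)\otimes_{U(\g_{\bar0})}E$. This exact functor is left adjoint to restriction from $G^\circ$ to $H$, and satisfies $(\Ind E)\otimes M\cong\Ind(E\otimes M)$. As $H$ acts trivially on the top exterior power of $\g_{\bar1}$, it is also right adjoint to restriction, and it commutes with duals.

\begin{definition}
A {\em tensor space} is a finite direct sum of tensor products of copies of $V$ and $V^*$. A {\em diagram map} between tensor spaces is a map built by linear combinations, compositions and tensor products from identity maps, super flips, evaluations and coevaluations. For $G=\OSp(V)$ we also allow the isomorphism $V\cong V^*$ and its inverse.
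\end{definition}

For the ordinary groups $\GL_m$, $\mathrm O_m$ and $\Sp_n$, every homomorphism between tensor spaces is a diagram map \cite{DP76}.

Let $\rho_0$ be the half sum of the positive roots of $H$. For $s\ge1$, let $\St_s$ be the Steinberg module of $H$ with highest weight $(p^s-1)\rho_0$, and let $H_s$ and $G_s$ be the $s$th Frobenius kernels of $H$ and $G^\circ$. The next lemma is well known.

\begin{lem}\label{lem:split}
Let $E$ be an $H$-module with no nonzero weight in $p^sX$. Then $H$ acts trivially on $\Hom_{H_s}(\St_s,\St_s\otimes E)$, and $\Ext^1_H(\St_s,\St_s\otimes E)=0$. Hence an extension of $E''$ by $E'$ splits after tensoring with $\St_s$, provided that $E'\otimes E''^*$ has no nonzero weight in $p^sX$.
\end{lem}

\begin{proof}
The $H_sT$-module $\St_s\otimes E$ is filtered by the baby Verma modules of highest weights $(p^s-1)\rho_0+\zeta$, where $\zeta$ runs over the weights of $E$. Since $\St_s$ is simple and projective over $H_s$, the weights of $Y=\Hom_{H_s}(\St_s,\St_s\otimes E)$ are the weights of $E$ which lie in $p^sX$. So $Y$ is trivial, and the Ext group is $H^1(H/H_s,Y)=0$.
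\end{proof}

\subsection{}
\label{subsec:Kac}

We assume that $G=\GL(V)$ in \S\S\ref{subsec:Kac}--\ref{subsec:shift}. Let $v_1,\dots,v_{m+n}$ be a homogeneous basis of $V$ whose first $m$ members are even, and let $e_{ij}$ be the matrix units. We have $\g=\g_{-1}\oplus\g_0\oplus\g_1$, with $\g_1=\Hom(V_1,V_0)$ and $\g_{-1}=\Hom(V_0,V_1)$. Let $u_\pm\in U(\g)$ be the product of the matrix units in $\g_{\pm1}$, in some order.

For a $G$-module $M$, we define the {\em transfer} (cf.~\cite{Go00})
\[
\Tr:M^H\longrightarrow M^G,\qquad v\mapsto u_+u_-v.
\]
To see that $\Tr v$ is invariant, note that $U(\g)u_-v$ is a quotient of the module $U(\g)\otimes_{U(\g_0+\g_{-1})}ku_-$. Every nonzero submodule of the latter contains $u_+\otimes u_-$. So this vector generates a simple module of highest weight $0$, which is trivial. Clearly $\Tr$ commutes with $G$-homomorphisms.

For an $H$-module $E$, the Kac module is
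\[
K(E)=U(\g)\otimes_{U(\g_0+\g_1)}E=\wedge\g_{-1}\otimes E.
\]
We call $E$ its top and $u_-E$ its bottom. Let $\pr:K(E)\to E$ be the projection. The {\em expectation value} of a $G$-map $\varphi:K(E)\otimes A\to K(E)\otimes B$ is
\[
\ev{\varphi}=(\pr\otimes1)\circ\varphi|_{E\otimes A}\in\Hom_H(E\otimes A,E\otimes B).
\]

By a {\em Steinberg twist of level $r$} we mean the tensor product $S$ of $\St_r$ with a character of $H$. If $\la$ is its highest weight, then the residues
\begin{equation}\label{eq:ab}
a=\la_i-i+1\quad(1\le i\le m),\qquad b=j-1-m-\la_{m+j}\quad(1\le j\le n)
\end{equation}
in $\mathbb F_p$ do not depend on $i$ and $j$. By Kac's formula \cite{Kac78}, which is an identity over $\Z$, the element $u_+u_-$ acts on the top of $K(S)$ by
\[
\pm\prod_{i,j}(\la_i+\la_{m+j}+m+1-i-j)=\pm(a-b-1)^{mn}.
\]
We call $S$ {\em typical} if $a\ne b+1$.

\begin{lem}\label{lem:Kac}
Let $S$ be a typical Steinberg twist of level $r$, let $K=K(S)$, and let $A,B$ be $G$-modules.
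\begin{enumerate}
\item $K$ is simple over $G_r$, even as an ungraded module. Its dual is the Kac module of the typical Steinberg twist $(u_-S)^*$.
\item The map $\varphi\mapsto\ev\varphi$ is a bijection from $\Hom_G(K\otimes A,K\otimes B)$ onto $\Hom_H(S\otimes A,S\otimes B)$.
\item Let $\varepsilon\in\End_H(K)$ be the projection onto the bottom. There is $c\in k^\times$ such that $\ev{\Tr(\varepsilon\otimes\psi)}=c\cdot1_S\otimes\psi$ for all $\psi\in\Hom_H(A,B)$. In particular $\Tr\varepsilon=c\cdot 1_K$, and $K$ is a summand of $\Ind(u_-S)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A nonzero submodule meets the bottom, so it contains $u_-S$, and then it contains $u_+u_-S=S$. The dual is simple with top $(u_-S)^*$, and is a Kac module for dimension reasons. Its simplicity forces $u_+u_-\neq0$ on the top.

(2) By (1), $K$ is coinduced from the $(H,\g_{-1})$-module $S$. So $\varphi\mapsto(\pr\otimes1)\varphi$ identifies the $G$-maps with the $(H,\g_{-1})$-maps $K\otimes A\to S\otimes B$. Now $K\otimes A$ is freely generated over $\wedge\g_{-1}$ by $S\otimes A$.

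(3) Expand the action of $u_+u_-$ on $\varepsilon\otimes\psi$. A term can map the top to the top only if all factors of $u_-$ multiply $\varepsilon$ on the right and all factors of $u_+$ multiply it on the left. This term is $\pm u_+\varepsilon u_-\otimes\psi$. Finally, the transfer of the $H$-map $K\to u_-S\subset\Ind(u_-S)$ splits the natural map $\Ind(u_-S)\to K$, up to the scalar $c$.
\end{proof}

Let $K_r$ be the Kac module of the Steinberg twist of level $r$ with highest weight
\[
\la_i=n+(p^r-1)(m-i)\quad(i\le m),\qquad \la_{m+j}=(p^r-1)(n-j)\quad(j\le n).
\]
Here $a-b=2$, so $K_r$ is simple. Let $\Lambda_r$ be the partition whose $i$th row has length $\la_i$ for $i\le m$, and whose remaining rows form columns of lengths $\la_{m+1},\dots,\la_{m+n}$. Put $D_r=|\Lambda_r|$. Over $\Q$, the Schur functor of shape $\Lambda_r$ takes $V$ to the simple module of highest weight $\la$ \cite{BR87}. This is a Kac module since $\la$ is typical, and $K_r$ is its reduction modulo $p$.

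\begin{lem}\label{lem:summand}
We have $V^{\otimes D_r}=(K_r\otimes Y)\oplus M$, where $Y$ is a nonzero trivial module and $K_r$ is not a composition factor of $M$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:Kac}, $K_r$ and its dual are simple and projective over $G_r$. So the $K_r$-isotypic part of the $G_r$-module $V^{\otimes D_r}$ has a unique complement $M$. Both are $G$-stable, and the isotypic part has the form $K_r\otimes Y$, where $G_r$ acts trivially on $Y$. Reduction modulo $p$ shows that $Y\ne0$.

Let $\zeta$ be a weight of $Y$. The coordinates of $\zeta$ have sum zero. For each $i$, either the top or the bottom of $K_r$ has a weight whose $i$th coordinate is zero. Since all weights of $V^{\otimes D_r}$ are nonnegative, we get $\zeta_i\ge0$ for all $i$. Thus $\zeta=0$.
\end{proof}

\subsection{}

Let $\Omega=\sum_{i,j}(-1)^{|v_j|}e_{ij}\otimes e_{ji}$. It acts on $M\otimes V$ for every $G$-module $M$, and it acts on $V\otimes V$ as the super flip.

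\begin{definition}
The {\em Casimir operators} for $M$ are the $G$-maps $M\otimes A\to M\otimes B$, with $A,B$ tensor spaces, which are obtained from $\Omega$ and from the maps $1_M\otimes\alpha$, for diagram maps $\alpha$, by linear combinations, compositions, and tensoring on the right with identity maps.
\end{definition}

The expression for a Casimir operator defines an operator for every $M$, naturally in $M$. If $A$ is a tensor space, then a Casimir operator for $M\otimes A$ is one for $M$, because $\Omega_{M\otimes A,V}=\Omega_{M,V}+\Omega_{A,V}$ and the last term is a diagram map. The transposes of the Casimir operators for $M$ are the Casimir operators for $M^*$. Partial supertraces over factors $V$ or $V^*$ preserve Casimir operators.

\begin{lem}\label{lem:trace}
If $\varphi$ is a Casimir operator for $K_1$, then its partial supertrace $\str_{K_1}\varphi$ is a diagram map.
\end{lem}

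\begin{proof}
Let $\Omega_i$ be the action of $\Omega$ on $M$ and the $i$th factor of $M\otimes V^{\otimes d}$. By inserting evaluations and coevaluations, we can give each occurrence of $\Omega$ its own tensor factor. So it suffices to treat $\varphi=\Omega_1\cdots\Omega_d$.

For a superspace $W$ over $\Q$, let $M$ be the value on $W$ of the Schur functor of shape $\Lambda_1$. It is cut out of $W^{\otimes D_1}$ by a Young idempotent, and $\Omega_i$ acts as a sum of transpositions. Therefore
\[
\str_M(\Omega_1\cdots\Omega_d)=\sum_{\sigma\in\mathfrak S_d}c_\sigma(\operatorname{sdim}W)\,\sigma
\]
for polynomials $c_\sigma\in\Q[x]$ which do not depend on $W$. Take $W=\Q^N$ purely even, with $N$ large. Since $M$ has a lattice stable under all $e_{ij}$, the left side is an integer matrix, and $c_\sigma(N)$ is one of its entries. So $c_\sigma$ takes integer values at all large integers, and hence at all integers. Now take $W=\Q^{m|n}$ and reduce modulo $p$.
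\end{proof}

For an $H$-module $E$, define endomorphisms of $E\otimes V_0$ and $E\otimes V_1$, respectively, by
\[
\omega_0=\sum_{i,j\le m}e_{ij}\otimes e_{ji},\qquad \omega_1=-m-\sum_{i,j>m}e_{ij}\otimes e_{ji}.
\]

\begin{lem}\label{lem:Omega}
\begin{enumerate}
\item On $K(E)\otimes V$, the operator $\Omega$ acts by $K(\omega_0)$ on the submodule $K(E\otimes V_0)$, and by $K(\omega_1)$ on the quotient $K(E\otimes V_1)$.
\item Let $E=S\otimes V_1^{\otimes d}$, where $S$ is a Steinberg twist of level $1$ with residues $a,b$. Let $h\in k[x]$ and $g=(x-a)^mh$. Then $\ev{g(\Omega)}$ is zero on $E\otimes V_0$, and equals $(\omega_1-a+1)^mh(\omega_1)$ on $E\otimes V_1$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\Omega=\omega_0$ on $E\otimes V_0$. For $w\in E$ and $i>m$, we have
\[
\Omega(w\otimes v_i)=\omega_1(w\otimes v_i)+(-1)^{|w|}\sum_{j\le m}e_{ij}\cdot(w\otimes v_j),
\]
where the dot is the diagonal action. This proves (1).

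For (2), note that $\Omega$ commutes with the diagonal action, and that $\pr\otimes1$ sends $e_{ij}\cdot(w\otimes v_l)$ to $(-1)^{|w|}\delta_{jl}\,w\otimes v_i$ when $j,l\le m<i$. Iterating the displayed formula, we obtain an identity of series in $u^{-1}$ on $E\otimes V_1$:
\[
\ev{(u-\Omega)^{-1}}=\big(1+\tr_{V_0}(u-\omega_0)^{-1}\big)(u-\omega_1)^{-1}.
\]
The first factor has coefficients in the centre of $U(\mathfrak{gl}_m)$. By the Perelomov-Popov formula \cite[\S7.1]{Mo07}, it acts on a highest weight module of weight $\la$ by $\prod_{i\le m}(u-\la_i+i)/(u-\la_i+i-1)$. On $E$ this is $(u-a+1)^m/(u-a)^m$. Multiplying by $g(u)$ and taking the coefficient of $u^{-1}$ gives the formula on $E\otimes V_1$.

Finally, $S\otimes V_0$ has a Weyl filtration of length $m$, and $\omega_0$ acts on each of its factors by $\la_i-i+1=a$. So $(\omega_0-a)^m=0$.
\end{proof}

\subsection{}
\label{subsec:shift}

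Let $\det_0$ be the determinant of $V_0$. We call $(K,K')$ an {\em adjacent pair} if $K=K(S)$ and $K'=K(S')$, where $S$ and $S'=S\otimes\det_0$ are both typical Steinberg twists of level $1$. In terms of the residues of $S$, this means that $a-b\notin\{0,1\}$. Since $p>2$, there is an adjacent pair with $K=K_1$. By Lemma~\ref{lem:Kac}(1), if $(K,K')$ is an adjacent pair, then so is $(K'^*,K^*)$.

On $K\otimes V^{\otimes d}$, let $x_i$ be the action of $\Omega$ on $(K\otimes V^{\otimes(i-1)})\otimes V$. Together with the flips, these Casimir operators define an action of the degenerate affine Hecke algebra of $\mathfrak S_d$.

\begin{lem}\label{lem:Kato}
Let $(K,K')$ be an adjacent pair. Every nonzero $G$-map $K'\to K\otimes V^{\otimes m}$ is a split injection. Every endomorphism of $K\otimes V^{\otimes m}$ which factors through $K'$ is a Casimir operator for $K$.
\end{lem}

\begin{proof}
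By Lemma~\ref{lem:Omega}(1), $K\otimes V^{\otimes m}$ has a filtration, stable under all $x_i$, by Kac modules of Weyl modules. The factors are indexed by the paths of $m$ steps through dominant weights which start at $\la$ and increase one coordinate by $1$ at each step. On such a factor, $x_i$ acts by the expression in \eqref{eq:ab} for the coordinate increased at the $i$th step, evaluated just before that step.

Let $Z$ be the joint generalized eigenspace of $x_1,\dots,x_m$ for the eigenvalues $(a,\dots,a)$. As $b\ne a$ and $a+1\ne a$, the paths contributing to $Z$ are those which increase each of the first $m$ coordinates once. All $m!$ orders are allowed, since $\la_1>\dots>\la_m$. So $Z$ is filtered by $m!$ copies of $K'$. Its top is semisimple because $\Ext^1_H(S',S')=0$, and hence $Z=K'\otimes Y$ with $\dim Y=m!$.

A $G$-map between $K'$ and $K\otimes V^{\otimes m}$, in either direction, is determined by the induced $H$-map between $S'$ and $S\otimes V_0^{\otimes m}$. The last module is tilting, and contains the simple Weyl module $S'$ exactly $m!$ times in a Weyl filtration. So both spaces of $G$-maps have dimension at most $m!$, and all these maps factor through $Z$. This proves the first claim. It also shows that the endomorphisms in the second claim lie in $1\otimes\End Y$.

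The projection onto $Z$ is a polynomial in the $x_i$. The degenerate affine Hecke algebra acts on $Y$ with all $x_i-a$ nilpotent. By Kato's theorem \cite[Theorem 4.3.2]{Kl05}, it has a unique simple module with this property, and that module has dimension $m!$. So the algebra maps onto $\End Y$.
\end{proof}

For a tensor space $B$, let $\mc C(K,B)\subset\End_H(S\otimes B)$ be the space of expectation values of the Casimir operators on $K\otimes B$. We identify $\End_H(S\otimes B)$ with $\End_H(S'\otimes B)$ by twisting with $\det_0$.

\begin{lem}\label{lem:shift}
For an adjacent pair $(K,K')$, we have $\mc C(K,B)=\mc C(K',B)$.
\end{lem}

\begin{proof}
Put $A=V^{\otimes m}$. The inclusion $S\otimes\det_0\subset S\otimes V_0^{\otimes m}$ extends to a $G$-map $\iota:K'\to K\otimes A$. By Lemma~\ref{lem:Kato} it has a left inverse $\pi$. Let $\varphi$ be a Casimir operator on $K\otimes B$. Let it act on $K\otimes A\otimes B$ through the outer factors, and put
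\[
\varphi'=(\pi\otimes1_B)\circ\varphi\circ(\iota\otimes1_B)\in\End_G(K'\otimes B).
\]
For weight reasons, $\pr\circ\pi$ vanishes on $\g_{-1}K\otimes V_0^{\otimes m}$. Therefore $\ev{\varphi'}=\ev\varphi$.

We claim that $\varphi'$ is a Casimir operator for $K'$. Let $\iota^\flat:K'\otimes A^*\to K$ and $\pi^\flat:K\to K'\otimes A^*$ correspond to $\iota$ and $\pi$ by adjunction. Then $\varphi'$ is the partial supertrace over $A^*$ of
\[
(\pi^\flat\otimes1_B)\circ\varphi\circ(\iota^\flat\otimes1_B)=\tilde\varphi\circ(\pi^\flat\iota^\flat\otimes1_B).
\]
Here $\tilde\varphi$ is the Casimir operator for $K'\otimes A^*$ given by the same expression as $\varphi$, and the equality holds by naturality. The transpose of $\pi^\flat\iota^\flat$ is an endomorphism of $K'^*\otimes A$ which factors through $K^*$. By Lemma~\ref{lem:Kato} for the pair $(K'^*,K^*)$, it is a Casimir operator. Hence so is $\pi^\flat\iota^\flat$, and the claim follows.

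We have shown that $\mc C(K,B)\subset\mc C(K',B)$. In the same way, $\mc C(K'^*,B^*)\subset\mc C(K^*,B^*)$. By Lemma~\ref{lem:Kac}(2) and transposition, the second inclusion gives $\dim\mc C(K',B)\le\dim\mc C(K,B)$.
\end{proof}

\begin{prop}\label{prop:Casimir}
For every $H$-map $\psi$ between tensor spaces, $\Tr(\varepsilon\otimes\psi)$ is a Casimir operator for $K_1$.
\end{prop}

\begin{proof}
Let $(K,K')$ be the adjacent pair with $K=K_1$, and let $P$ be the projection of $V$ onto $V_1$. Using evaluations and coevaluations, we may assume that $\psi$ is an endomorphism of a tensor power of $V$. By the invariant theory of $\GL_m\times\GL_n$, it is then a linear combination of maps $\sigma(P^{\otimes d}\otimes1)\sigma'$, with $\sigma,\sigma'$ permutations. By Lemma~\ref{lem:Kac}, it therefore suffices to show that
\[
1_S\otimes P^{\otimes d}\in\mc C(K,V^{\otimes d})\qquad\text{for all }d\ge0 .
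\]
This is clear for $d=0$. Assume that $\varphi$ is a Casimir operator with $\ev\varphi=1\otimes P^{\otimes d}$.

Put $E=S\otimes V_1^{\otimes d}$. Since $V_1=V/V_0$ as a module over $\g_0+\g_1$, the map $1\otimes P^{\otimes d}$ extends to a $G$-map $q:K\otimes V^{\otimes d}\to K(E)$. The maps $(\pr\otimes1)\varphi$ and $\pr\circ q$ from $K\otimes V^{\otimes d}$ to $S\otimes V^{\otimes d}$ commute with $\g_{-1}$, because $\g_{-1}V_1=0$. They agree on $S\otimes V^{\otimes d}$, so they are equal. By the naturality of $\Omega$, for every polynomial $g$ we get
\[
\ev{(\varphi\otimes1)\,g(x_{d+1})}=\ev{g(\Omega)}\circ(1\otimes P^{\otimes d}\otimes1_V),
\]
where $\Omega$ on the right acts on $K(E)\otimes V$. By Lemma~\ref{lem:Omega}(2),
\[
(\omega_1-a+1)^m\,h(\omega_1)\,(1\otimes P^{\otimes(d+1)})\in\mc C(K,V^{\otimes(d+1)})\qquad\text{for all }h\in k[x].
\]

By Lemma~\ref{lem:shift}, the induction hypothesis also holds for $K'$. Passing from $K$ to $K'$ replaces $a$ by $a+1$ and does not change $\omega_1$. So the same argument, followed by Lemma~\ref{lem:shift}, gives
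\[
(\omega_1-a)^m\,h(\omega_1)\,(1\otimes P^{\otimes(d+1)})\in\mc C(K,V^{\otimes(d+1)})\qquad\text{for all }h\in k[x].
\]
The polynomials $(x-a+1)^m$ and $(x-a)^m$ are coprime, and the induction step follows.
\end{proof}

\subsection{}

We now allow both choices of $G$ again, and regard $K_r$ as a $G$-module by restriction.

\begin{thm}\label{thm:FFT}
Let $G$ be $\GL(V)$ or $\OSp(V)$, and assume that $p^{r-1}\ge(m+n)^2$. Every $G$-map between tensor spaces which factors through $K_r\otimes M$, for some $G$-module $M$, is a diagram map.
\end{thm}

\begin{proof}
{\em The case $G=\GL(V)$.} Consider the $H$-invariant tensor
\[
\theta=\str_{K_1}\big((\varepsilon\otimes1)\,\Omega_1\cdots\Omega_d\big)\in C:=\End(V^{\otimes d}).
\]
Up to sign, its entries are the numbers $\str_{K_1}(\varepsilon y_1\cdots y_d)$, where the $y_i$ are matrix units. By Lemma~\ref{lem:Kac}(1), the restricted enveloping algebra of $\g$ maps onto $\End_kK_1$. It is spanned by monomials of degree less than $p(m+n)^2$. So we can choose $d<p^r$ with $\theta\ne0$.

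Let $\chi$ be any $H$-map between tensor spaces. Since $\Tr$ commutes with $G$-maps,
\[
\Tr(\theta\otimes\chi)=\str_{K_1}\big(\Tr(\varepsilon\otimes\chi)\circ\Omega_1\cdots\Omega_d\big),
\]
where $\chi$ and the $\Omega_i$ use different tensor factors. By Proposition~\ref{prop:Casimir} and Lemma~\ref{lem:trace}, $\Tr(\theta\otimes\chi)$ is a diagram map.

Now let $\varphi:A\to B$ factor through $K_r\otimes M$. By Lemma~\ref{lem:Kac}(3) for $K_r$, we have $\varphi=\Tr(\beta\alpha)$ for some $H$-maps $\alpha:A\to\St_r\otimes E$ and $\beta:\St_r\otimes E\to B$. As $d<p^r$, the module $C$ has no nonzero weight in $p^rX$. By Lemma~\ref{lem:split}, the injection
\[
1\otimes\theta:\St_r\otimes E\longrightarrow\St_r\otimes E\otimes C
\]
has a left inverse $\pi$. Thus $\beta\alpha=\chi\circ(1_A\otimes\theta)$, with $\chi=\beta\pi(\alpha\otimes1_C)$. This exhibits $\beta\alpha$ as a contraction of $\theta\otimes\chi$. So $\varphi$ is a contraction of $\Tr(\theta\otimes\chi)$, and it is a diagram map.

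\smallskip
{\em The case $G=\OSp(V)$.} Write $\hat G=\GL(V)$ and $\hat H=\GL_m\times\GL_n$. Let $\mc T$ be the tensor algebra of $V^{\otimes2}\oplus V^{*\otimes2}$. We may regard the given map as a $G$-invariant vector in a tensor space $A$. By hypothesis, it is the partial supertrace over $K_r$ of a $G$-invariant vector $\varphi$ in $Q=\End(K_r)\otimes A$. We shall prove the following.
\begin{itemize}
\item[$(*)$] $\varphi$ is obtained from an element of $(Q\otimes\mc T)^{\hat G}$ by contracting $\mc T$ with the bilinear form of $V$ and its inverse.
\end{itemize}
This suffices, since the partial supertrace over $K_r$ of such an element is a diagram map by the first case.

Let $\mc F$ be the affine superscheme of nondegenerate even supersymmetric forms on $V$. Its coordinate ring is
\[
R=R_0\otimes\wedge(V_0\otimes V_1),\qquad R_0=k[\hat H/(\mathrm O_m\times\Sp_n)].
\]
Over any commutative superalgebra, such a form is the orthogonal sum of a symmetric form of rank $m$ and a symplectic form of rank $n$, both with even entries. So it becomes standard after a faithfully flat extension. Hence $\hat G\to\mc F$ is a $G$-torsor, and $\varphi$ is the value at the standard form of some $\Phi\in(Q\otimes R)^{\hat G}$.

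The entries of the tautological form $\beta$ and of its inverse define a $\hat G$-equivariant algebra map $\gamma:\mc T\to R$. We claim that
\begin{equation}\label{eq:surj}
(Q\otimes\mc T)^{\hat H}\longrightarrow(Q\otimes R)^{\hat H}\quad\text{is surjective.}
\end{equation}
Write $\beta=\beta_d+\beta_o$ as the sum of its diagonal and off-diagonal blocks. The entries of $\beta_o$ are odd, so $\beta_d^{-1}=\sum_{j\ge0}(\beta^{-1}\beta_o)^j\beta^{-1}$ is a finite sum. Therefore the $\hat H$-maps into $R$ given by the entries of $\beta_d$, $\beta_d^{-1}$ and $\beta_o$ all factor $\hat H$-equivariantly through $\gamma$.

Take an $\hat H$-invariant in $Q\otimes R_0\otimes\wedge^j(V_0\otimes V_1)$, with $j\le mn$. As an $\hat H$-module, $Q$ has the $r$th Steinberg module as a tensor factor. Since $mn<p^r$, Lemma~\ref{lem:split} for $\hat H$ lifts our invariant to $Q'\otimes R_0$, where $Q'=Q\otimes(V_0\otimes V_1)^{\otimes j}$. We have $(Q'\otimes R_0)^{\hat H}=Q'^{\,\mathrm O_m\times\Sp_n}$, and $Q'$ is an $\hat H$-summand of a tensor space by Lemma~\ref{lem:summand}. By the invariant theory of $\mathrm O_m$ and $\Sp_n$, the lift is a sum of images of tensors $\beta_d^{\otimes i}\otimes(\beta_d^{-1})^{\otimes l}$ under $\hat H$-maps into $Q'$. This proves \eqref{eq:surj}.

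By Lemma~\ref{lem:Kac}(3), there is $\vartheta\in\End_{\hat H}Q$ with $\Tr\vartheta=1_Q$. Then $\Phi=\Tr((\vartheta\otimes1)\Phi)$. Lift $(\vartheta\otimes1)\Phi$ by \eqref{eq:surj} and take the transfer of the lift. The result is a $\hat G$-invariant which $1\otimes\gamma$ maps to $\Phi$. Evaluating at the standard form gives $(*)$.
\end{proof}

\begin{rem}
\begin{enumerate}
\item By \cite{CEKO23}, the factorization hypothesis in Theorem~\ref{thm:FFT} cannot be omitted.
\item Even for $\GL(V)$, the assumption $p>2$ is essential to our argument, because there is no adjacent pair when $p=2$.
\end{enumerate}
\end{rem}

\section{Applications to modular super Kazhdan-Lusztig theory}
\label{sec:KL}

\subsection{}

Put $\delta=m-n$ and $A(V)=V^{\otimes d}\otimes V^{*\otimes d'}$, where we take $d'=0$ if $G=\OSp(V)$. Let $\mc B$ be the walled Brauer algebra $B_{d,d'}(\delta)$, respectively the Brauer algebra $B_d(\delta)$, over $k$. It acts on $A(V)$, and its image consists of the diagram maps.

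Let $N\equiv\delta\pmod p$ be large and odd, and let $G_{(N)}$ be $\GL_N$, respectively $\SO_N$. Then $\mc B\cong\End_{G_{(N)}}A(k^N)$ by \cite{DP76}. So a primitive idempotent $f\in\mc B$ cuts out an indecomposable tilting module $T_N(\kappa)=fA(k^N)$. Its highest weight $\kappa$ is given by a pair of partitions, respectively by a partition.

We recall the character formula of Riche and Williamson \cite{RW22}, which holds for all $p$ and $N$. Let $\nu$ be a dominant weight. The Weyl multiplicity $(T_N(\kappa):\Delta_N(\nu))$ is zero unless $\kappa=w\cdot\omega$ and $\nu=y\cdot\omega$ for the same $\omega$ in the closed fundamental alcove, where the affine Weyl group acts by the $p$-dilated dot action. In that case, choose $w$ and $y$ maximal in their cosets modulo the stabilizer of $\omega$. Then
\begin{equation}\label{eq:RW}
(T_N(\kappa):\Delta_N(\nu))={}^pn_{y,w}(1),
\end{equation}
where ${}^pn_{y,w}$ is the antispherical $p$-Kazhdan-Lusztig polynomial.

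Introduce variables $\pp_j$, for $j\in\Z\setminus\{0\}$ if $G=\GL(V)$, and for $j\ge1$ if $G=\OSp(V)$. Let $\chi_\nu\in\Q[\pp_j]$ be the universal Weyl character \cite{Ko89, KT87}. For all large $N$, it becomes the character of $\Delta_N(\nu)$ under $\pp_j\mapsto\tr(g^j)$. Define
\[
t_\kappa=\sum_\nu\,(T_N(\kappa):\Delta_N(\nu))\,\chi_\nu .
\]
Let $\spec:\Q[\pp_j]\to\Q[X]$ be the ring homomorphism given by
\[
\spec(\pp_j)=\sum_{\zeta}e^{j\zeta}-(-1)^j\sum_{\zeta'}e^{j\zeta'},
\]
where $\zeta$ and $\zeta'$ run over the weights of $V_0$ and $V_1$, respectively. The next statement is proved by lifting idempotents, as in \cite{CW12}.

\begin{prop}\label{prop:spec}
The polynomial $t_\kappa$ attached to $f$ does not depend on the large integer $N$, and $\ch fA(V)=\spec(t_\kappa)$.
\end{prop}

\begin{proof}
Let $\mathbb O$ be the ring of Witt vectors of $k$. Lift $f$ to an idempotent $\tilde f$ of the same diagram algebra over $\mathbb O[[x]]$, with parameter $\delta+x$. The supertrace of a diagram composed with a torus element $g$ is a product of factors $\str(g^j)$, one for each loop in the closure of the diagram. Replace these factors by $\pp_j$, with $\pp_0=\delta+x$, and with $\pp_{-j}=\pp_j$ in the ortho-symplectic case. Then $\tilde f$ gives an element $t(x)\in\mathbb O[[x]][\pp_j]$.

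By construction, $t(0)$ specializes to the supercharacter of $fA(V)$, and $t(N-\delta)$ specializes to the character of $fA(k^N)$. For large $N$, the power sums which occur are algebraically independent on the torus of $G_{(N)}$. So $t(N-\delta)$ is the polynomial $t_\kappa$ computed with this $N$. Its coefficients with respect to the $\chi_\nu$ are nonnegative integers, bounded by those of the character of $A(k^N)$. Hence it takes only finitely many values as $N$ varies. A nonzero power series over $\mathbb O$ has finitely many zeros in $p\mathbb O$, so $t(x)$ is constant in $x$. The signs in $\spec$ convert supercharacters into characters.
\end{proof}

\subsection{}

Fix $r$ with $p^{r-1}\ge(m+n)^2$. Let $\kappa_0$ be the $p$-regularization of the partition $\Lambda_r$. By \cite{Ja76}, the simple module $D^{\kappa_0}$ of $\mathfrak S_{D_r}$ is a composition factor of the Specht module $\mathsf S^{\Lambda_r}$. Let $f_0\in k\mathfrak S_{D_r}$ be a primitive idempotent belonging to $D^{\kappa_0}$. The module $f_0(k^N)^{\otimes D_r}$ is the indecomposable tilting module of $\GL_N$ with highest weight $\kappa_0$, and its character is the symmetric function
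\[
\tau=\sum_\nu\,[\mathsf S^\nu:D^{\kappa_0}]\,s_\nu\in\Q[\pp_1,\pp_2,\dots],
\]
where $s_\nu$ is the Schur function; see \cite{Er94}. Thus $\tau$ is also given by \eqref{eq:RW}.

\begin{definition}
Let $\mc P$ be the set of all $\kappa$ such that $t_\kappa$ occurs in the expansion of $\tau\,\pp_1^{\,d}\,\pp_{-1}^{\,d'}$ into indecomposable tilting characters, for some $d,d'\ge0$ (with $d'=0$ if $G=\OSp(V)$).
\end{definition}

\begin{prop}\label{prop:indec}
The characters of the indecomposable summands of the $G$-modules $K_r\otimes A$, where $A$ runs over the tensor spaces, are exactly the nonzero elements $\spec(t_\kappa)$ with $\kappa\in\mc P$.
\end{prop}

\begin{proof}
Write $V^{\otimes D_r}=(K_r\otimes Y)\oplus M$ as in Lemma~\ref{lem:summand}. By Theorem~\ref{thm:FFT} for $\GL(V)$, the image of $k\mathfrak S_{D_r}$ contains $1\otimes\End Y$, extended by zero on $M$. So $Y$ is a simple $\mathfrak S_{D_r}$-module which does not occur in $M$.

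The $\GL(V)$-character of $f_0V^{\otimes D_r}$ is a sum of characters of reductions of Schur modules, and the one of shape $\Lambda_r$ is among them. So $K_r$ is a composition factor of $f_0V^{\otimes D_r}$, and $f_0Y\neq0$. It follows that $Y=D^{\kappa_0}$ and $f_0V^{\otimes D_r}\cong K_r$.

Now decompose $f_0\otimes1$ into primitive idempotents $f$ in the appropriate algebra $\mc B$. They correspond to the terms $t_\kappa$ of $\tau\,\pp_1^{\,d}\,\pp_{-1}^{\,d'}$, and they decompose $K_r\otimes V^{\otimes d}\otimes V^{*\otimes d'}$. By Theorem~\ref{thm:FFT}, the local algebra $f\mc Bf$ maps onto the endomorphism algebra of the summand cut out by $f$. So this summand is zero or indecomposable. Its character is $\spec(t_\kappa)$ by Proposition~\ref{prop:spec}.
\end{proof}

\subsection{}

For $\GL(V)$ we use the upper triangular Borel subgroup. For $\OSp(V)$, put $\ell=\lfloor m/2\rfloor$. Let $\pm\epsilon_1,\dots,\pm\epsilon_\ell$ be the nonzero weights of $V_0$, and let $\pm\epsilon_{\bar1},\dots,\pm\epsilon_{\overline{n/2}}$ be the weights of $V_1$. We use the Borel subgroup defined by
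\[
\epsilon_{\bar1}>\dots>\epsilon_{\overline{n/2}}>\epsilon_1>\dots>\epsilon_\ell>0.
\]
Let $\Phi_0^+$ and $\Phi_1^+$ be the sets of even and odd positive roots. Let $\rho_1$ be the half sum of $\Phi_1^+$, and put $\rho=\rho_0-\rho_1$. The simple roots define a partial order on $X$, and a height for each $\gamma\ge0$. Dominance of a weight always refers to $H$.

We say that $G$ is of {\em type $D$} if $G=\OSp(V)$ and $m$ is even. Then $G/G^\circ$ is generated by a reflection $\sigma$ which normalizes the Borel subgroup and changes the sign of $\epsilon_\ell$. We write $\xi_\ell$ for the coefficient of $\epsilon_\ell$ in a weight $\xi$. In the other cases, $G$ is $G^\circ$ or $G^\circ\times\{\pm1\}$.

Let $T_H(\eta)$ be the indecomposable tilting $H$-module of highest weight $\eta$. The module $\Ind T_H(\eta)$ has the highest weight $\xi=\eta+2\rho_1$, with multiplicity one. We define the {\em tilting module} $T(\xi)$ of $G^\circ$ to be its indecomposable summand containing this weight. We say that a statement holds for {\em sufficiently dominant} $\xi$ if it holds whenever $\langle\xi,\alpha^\vee\rangle$ exceeds some constant, depending only on $G$ and $p$, for all $\alpha\in\Phi_0^+$.

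\begin{lem}\label{lem:unique}
Let $Q$ be a summand of $\Ind E$, where $E$ is a tilting $H$-module, and let $\xi$ be a maximal weight of $Q$. If $\xi$ is sufficiently dominant, then $T(\xi)$ is a summand of $Q$.
\end{lem}

\begin{proof}
Put $\eta=\xi-2\rho_1$. We require that $\eta+\sum_{\beta\in\Phi_1^+}c_\beta\beta$ be dominant whenever all $c_\beta\in\{0,\pm1\}$.

Let $\mathbf B$ be the negative Borel subgroup of $G^\circ$, with even part $\mathbf B_0$ and Lie superalgebra $\mathfrak b$. Let $I$ be the $\mathbf B$-module coinduced from the character $\eta$ of $\mathbf B_0$. Its weights are obtained from $\eta$ by adding distinct odd positive roots, so there is a surjection $I\to k_\xi$. Let $I'$ be the kernel.

As a $\mathbf B$-module, $\Ind E$ is filtered by the modules induced from the $\mathbf B_0$-modules $\wedge^j(\g_{\bar1}/\mathfrak b_{\bar1})\otimes E$. For dominant $\zeta$ we have $\Ext^1_{\mathbf B_0}(E,k_\zeta)=\Ext^1_H(E,\nabla(\zeta))=0$, by Kempf's vanishing theorem. Our requirement on $\eta$ therefore gives $\Ext^1_{\mathbf B}(Q,I')=0$.

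Since $\xi$ is maximal, a linear form on $Q_\xi$ is a $\mathbf B$-map $Q\to k_\xi$. It lifts to $I$, and the lift corresponds to a $\mathbf B_0$-map $Q\to k_\eta$, that is, to an $H$-map $Q\to\nabla(\eta)$. The restriction of $Q$ to $H$ is tilting, because $\wedge\g_{\bar1}$ is tilting for odd $p$. So this $H$-map lifts to $T_H(\eta)$. By adjunction we obtain a $G^\circ$-map $Q\to\Ind T_H(\eta)$ which induces the given linear form in weight $\xi$.

Apply the same argument to $Q^*$ and the opposite Borel subgroup, and dualize. This shows that every vector of $Q_\xi$ is in the image of a $G^\circ$-map $\Ind T_H(\eta)\to Q$. Hence some endomorphism of $T(\xi)$ factors through $Q$ and is nonzero in weight $\xi$. It is not nilpotent, so it is invertible.
\end{proof}

\begin{lem}\label{lem:exist}
If $\xi$ is sufficiently dominant, then $T(\xi)$ is a $G^\circ$-summand of $K_r\otimes A$ for some tensor space $A$.
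\end{lem}

\begin{proof}
Recall that $T_H((p^s-1)\rho_0+\nu)$ is a summand of $\St_s\otimes T_H(\nu)$ for dominant $\nu$.

We first note that the top $S$ of $K_s$, restricted to $H$, is a summand of some $\St_s\otimes E$, and that $K_s$ is a summand of some $\Ind(\St_s\otimes E')$. For $\GL(V)$ this follows from Lemma~\ref{lem:Kac}(3). For $\OSp(V)$, the space $\g_{\bar1}$ projects isomorphically onto $\Hom(V_0,V_1)$, so $K_s\cong\Ind S$. The $H$-module $S$ is tilting by Lemma~\ref{lem:summand}, and it is projective over $H_s$. By \cite[II.E.8]{Jan03}, its indecomposable summands are therefore of the form just recalled. Lemma~\ref{lem:split} now shows that any given exact sequence of $H$-modules, or of $G^\circ$-modules, splits after tensoring with $K_s$ for large $s$.

Choose a finite set of generators $\omega$ of the monoid of dominant weights. The $H$-modules $T_H(\omega)$ and the $G^\circ$-module $\Ind k$ are subquotients of tensor spaces, since $V$ is faithful. Fix $s$ so large that, for each of these modules $M$, the module $K_s\otimes M$ is a summand of the product of $K_s$ with a tensor space. Every $T_H(\eta)$ is a summand of a tensor product of modules $T_H(\omega)$. So
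\[
K_s\otimes\Ind T_H(\eta)\cong\Ind(K_s\otimes T_H(\eta))
\]
is a summand of some $\Ind(K_s\otimes A_1)\cong K_s\otimes A_1\otimes\Ind k$, and hence of some $K_s\otimes A_1\otimes A_2$, with $A_1,A_2$ tensor spaces.

If $\eta$ is sufficiently dominant, then by Lemma~\ref{lem:split} the coevaluation
\[
k\longrightarrow K_r\otimes K_r^*\otimes K_s^*\otimes K_s
\]
splits after tensoring with $\Ind T_H(\eta)$. Thus $\Ind T_H(\eta)$ is a summand of $K_r\otimes K_r^*\otimes K_s^*\otimes K_s\otimes A_1\otimes A_2$. The claim follows from Lemma~\ref{lem:summand}.
\end{proof}

\begin{thm}\label{thm:tilting}
Let $\xi$ be sufficiently dominant, with $\xi_\ell\ne0$ in type $D$. There exists $\kappa\in\mc P$ such that $\xi$ is a maximal weight of $\spec(t_\kappa)$. For every such $\kappa$,
\[
\spec(t_\kappa)=
\begin{cases}
\ch T(\xi)+\ch T(\sigma\xi)&\text{in type }D,\\
\ch T(\xi)&\text{otherwise.}
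\end{cases}
\]
\end{thm}

\begin{proof}
Let $Q$ be an indecomposable $G$-module having $T(\xi)$ as a $G^\circ$-summand. Outside type $D$, the restriction of $Q$ to $G^\circ$ is indecomposable, so it is $T(\xi)$. In type $D$, the index of $G^\circ$ is $2$, which is prime to $p$, so the restriction has at most two indecomposable summands. It contains the nonisomorphic summands $T(\xi)$ and $T(\xi)^\sigma=T(\sigma\xi)$. In all cases $\ch Q$ is the right side of the formula, and $\xi$ is a maximal weight of $Q$.

The existence of $\kappa$ now follows from Lemma~\ref{lem:exist} and Proposition~\ref{prop:indec}. Conversely, let $\kappa\in\mc P$ be such that $\xi$ is a maximal weight of $\spec(t_\kappa)$. By Proposition~\ref{prop:indec}, $\spec(t_\kappa)$ is the character of an indecomposable summand $Q$ of some $K_r\otimes A$. Over $G^\circ$, this is a summand of a module induced from a tilting $H$-module. By Lemma~\ref{lem:unique}, $T(\xi)$ is a summand of $Q$.
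\end{proof}

\subsection{}

For $\la\in X$, let $M(\la)$ be the Verma module of highest weight $\la$ over the distribution algebra $\mathrm{Dist}(G^\circ)$, and let $L(\la)$ be its simple quotient. The simple $G^\circ$-modules are the finite-dimensional $L(\la)$; their highest weights are listed in \cite{BK03, SW08}. We have $\ch M(\la)=e^\la/\mc D$, where
\[
\mc D=\frac{\prod_{\alpha\in\Phi_0^+}(1-e^{-\alpha})}{\prod_{\beta\in\Phi_1^+}(1+e^{-\beta})}
\]
is expanded as a series in the $e^{-\gamma}$ with $\gamma\ge0$. The composition multiplicities are defined by
\begin{equation}\label{eq:mult}
\ch M(\la)=\sum_{\mu\le\la}[M(\la):L(\mu)]\,\ch L(\mu).
\end{equation}
This system is unitriangular, so each weight multiplicity of $L(\la)$ is obtained by inverting a finite part of it. The following theorem therefore determines all irreducible characters.

\begin{thm}\label{thm:KL}
Let $\mu\in X$ and $t\ge1$. Choose a dominant weight $\nu$ with
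\[
\nu\equiv(p^t-1)\rho_0-\mu\pmod{p^tX},
\]
and with $|\nu_\ell|\ge p^t$ in type $D$. Let $s$ be sufficiently large, and put $\xi=(p^s-1)\rho_0+2\rho_1+\nu$. Then there exists $\kappa\in\mc P$ such that $\xi$ is a maximal weight of $\spec(t_\kappa)$. For every such $\kappa$, and every $\gamma\ge0$ of height less than $p^t$,
\[
[M(\mu+\gamma):L(\mu)]=\text{the coefficient of $e^{\xi-\gamma}$ in }\ \mc D\cdot\spec(t_\kappa).
\]
\end{thm}

\begin{proof}
Let $\hat Z_s(\la)$, $\hat L_s(\la)$ and $\hat Q_s(\la)$ be the baby Verma module of $G_sT$ with highest weight $\la$, its simple quotient, and the projective cover of that quotient. Then
\begin{equation}\label{eq:baby}
\mc D\cdot\ch\hat Z_s(\la)=e^\la\prod_{\alpha\in\Phi_0^+}(1-e^{-p^s\alpha}).
\end{equation}
The lowest weight of $\hat Z_s(\la)$ is $\la-\varpi$, where $\varpi=2(p^s-1)\rho_0+2\rho_1$, and $\ch\hat Z_s(\la)^*=\ch\hat Z_s(\varpi-\la)$. The triangular decomposition of $\mathrm{Dist}(G_s)$ gives the usual reciprocity (\cite{HN91}; cf.~\cite[II.11.4]{Jan03}):
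\begin{equation}\label{eq:recip}
\ch\hat Q_s(\la)=\sum_{\gamma\ge0}[\hat Z_s(\la+\gamma):\hat L_s(\la)]\,\ch\hat Z_s(\la+\gamma).
\end{equation}

The dimension of $L(\la)_{\la-\gamma}$ is the rank of the pairing, defined by $\la$, between the weight spaces $\pm\gamma$ of the positive and negative parts of $\mathrm{Dist}(G^\circ)$. If the height of $\gamma$ is less than $p^s$, then these spaces lie in $\mathrm{Dist}(G_s)$. So for $s\ge t$ and $\gamma$ of height less than $p^t$,
\begin{equation}\label{eq:period}
[M(\la+\gamma):L(\la)]=[\hat Z_s(\la+\gamma):\hat L_s(\la)].
\end{equation}
Taking $s=t$, we see that this number depends only on $\la$ modulo $p^tX$.

Put $E=T_H(\nu)$. Let $s\ge t$ be so large that Theorem~\ref{thm:tilting} applies to $\xi$, and that $E^*\otimes E\otimes\wedge\g_{\bar1}$ has no nonzero weight in $p^sX$. The module $Q=\Ind(\St_s\otimes E)$ is projective over $G_sT$, and it has $T(\xi)$ as a summand. As an $H$-module, $Q$ is filtered by the modules $\St_s\otimes E\otimes\wedge^j\g_{\bar1}$. By Lemma~\ref{lem:split}, the $H$-module $\Hom_{H_s}(\St_s\otimes E,Q)$ has only the weight zero, so it is trivial. By adjunction,
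\[
\End_{G_sT}Q=\End_{G^\circ}Q.
\]
Hence $T(\xi)$ is an indecomposable projective $G_sT$-module, and so is its dual.

The dual has lowest weight $-\xi$, while $\hat Q_s(\la)$ has lowest weight $\la-\varpi$ by \eqref{eq:recip}. Therefore $T(\xi)^*\cong\hat Q_s(\tilde\mu)$, where
\[
\tilde\mu=\varpi-\xi=(p^s-1)\rho_0-\nu\equiv\mu\pmod{p^tX}.
\]
Dualizing \eqref{eq:recip}, we obtain
\[
\ch T(\xi)=\sum_{\gamma\ge0}[\hat Z_s(\tilde\mu+\gamma):\hat L_s(\tilde\mu)]\,\ch\hat Z_s(\xi-\gamma).
\]
Let $\gamma$ have height less than $p^t$. By \eqref{eq:baby} and \eqref{eq:period}, the coefficient of $e^{\xi-\gamma}$ in $\mc D\cdot\ch T(\xi)$ is $[M(\mu+\gamma):L(\mu)]$. Outside type $D$, the result now follows from Theorem~\ref{thm:tilting}.

In type $D$ we must also check that $\mc D\cdot\ch T(\sigma\xi)$ does not contribute. Its weights are at most $\sigma\xi$. Let $\alpha_\pm$ be the two simple roots with $\alpha_+-\alpha_-=2\epsilon_\ell$. Then $\xi-\sigma\xi=\nu_\ell(\alpha_+-\alpha_-)$. So $\xi-\gamma\le\sigma\xi$ would force the height of $\gamma$ to be at least $|\nu_\ell|\ge p^t$.
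\end{proof}

\begin{rem}
The formula in Theorem~\ref{thm:KL} holds as soon as $s\ge t$ satisfies two explicit conditions: the dominance condition in the proof of Lemma~\ref{lem:unique}, and the condition on $E^*\otimes E\otimes\wedge\g_{\bar1}$. A larger $s$ is needed only to guarantee that $\kappa$ exists. So a search through the pairs $(s,\kappa)$ terminates, and every weight multiplicity is computed from finitely many of the numbers \eqref{eq:RW}. We do not give a closed combinatorial rule for $\kappa$ in terms of $\xi$.
\end{rem}

\begin{rem}
Let $G=\GL(1|1)$, with odd positive root $\beta$. Then $K_r=V$. Let $\xi=(i|j)$ with $i\ge2$, $j\ge0$ and $p\mid i+j$. By \cite{Pe71}, there is a simple $\mathfrak S_{i+j}$-module $D^\kappa$ which occurs once in each of the Specht modules of shapes $(i,1^j)$ and $(i-1,1^{j+1})$, and in no other hook. Since $\spec(s_\nu)=0$ unless $\nu$ is a hook, we get $\mc D\cdot\spec(t_\kappa)=e^\xi+e^{\xi-\beta}$. This agrees with the familiar equality $[M(\mu+\beta):L(\mu)]=1$ for $p\mid\mu_1+\mu_2$.
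\end{rem}

\begin{rem}
The rank $N$ in \eqref{eq:RW} grows with $p$. Hence Theorem~\ref{thm:KL} does not by itself give a formula in terms of ordinary Kazhdan-Lusztig polynomials when $m,n$ are fixed and $p$ is large. We leave that question open.
\end{rem}

\end{document}
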